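\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\ot}{\otimes}
\newcommand{\1}{\mathbf{1}}
\newcommand{\w}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Unitary VOAs with modular invariant character]{Regularity of unitary vertex operator algebras with modular invariant character}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that a unitary vertex operator algebra whose character is invariant under $\tau\mapsto-1/\tau$ is rational, $C_2$-cofinite and holomorphic. This converse of Zhu's theorem holds for every central charge. It follows that the classification at central charge $24$ needs no regularity hypothesis: exactly $70$ unitary vertex operator algebras of central charge $24$ have a modular invariant character and a nonzero weight one space. We also prove that $\dim V_2\le196884$ for every unitary vertex operator algebra $V$ of central charge $24$ with $V_1=0$, and that equality holds if and only if $V$ is strongly regular and holomorphic.
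\end{abstract}
\maketitle

\section{Introduction}

In the physics literature, a self-dual meromorphic conformal field theory is a unitary vertex operator algebra (VOA) with modular invariant character \cite{Go}. This is the setting in which Schellekens \cite{Sc} found his $71$ candidates for the weight one Lie algebra at central charge $24$. The mathematical classification was carried out in another setting, that of strongly regular holomorphic VOAs. There the list was confirmed in \cite{EMS}, and the last missing example, with Lie algebra $F_{4,6}A_{2,2}$, was constructed by Lam and Lin \cite{LL}. Each of the $70$ nonzero Lie algebras is now known to determine its VOA (see \cite{LS,BLS,MS}), and these VOAs are unitary \cite{La,CGGH}. Rationality and $C_2$-cofiniteness are assumed throughout this work, because orbifold theory depends on them.

By Zhu's theorem \cite{Z}, a strongly regular holomorphic VOA has a modular invariant character. To identify the two settings one needs the converse. The results in that direction which are known to us assume $C_2$-cofiniteness; see McRae \cite{Mc} and Wang and Yang \cite{WY}. The recent construction of conformal nets from unitary VOAs in \cite{O} also starts from strong regularity. The difficulty is that the character records only the dimensions of the weight spaces, whereas regularity concerns the products and all modules.

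In this article, we shall prove the converse in the unitary case: \emph{a unitary VOA with modular invariant character is strongly regular and holomorphic} (cf.\ Theorem \ref{main}). We do not assume finite generation, energy bounds, or the convergence of any trace function other than the character. Thus the modular invariance of one function implies that of all torus one-point functions \cite{Z} and of the partition functions of all genera \cite{CC}. At central charge $24$, the classification with $V_1\neq0$ becomes a theorem on all unitary VOAs with modular invariant character (cf.\ Corollary \ref{seventy}). When $V_1=0$, even the modular invariance can be dropped: \emph{every unitary VOA of central charge $24$ with $V_1=0$ satisfies $\dim V_2\le196884$, with equality exactly when it is strongly regular and holomorphic} (cf.\ Theorem \ref{kissing}). This is an analogue for the moonshine VOA $V^\natural$ of the optimality of the kissing number of the Leech lattice \cite[Chapter 13]{CS}. We do not settle the uniqueness conjecture for $V^\natural$ \cite{FLM}. Our result shows that, for unitary VOAs, it is equivalent to the uniqueness of the solution of this extremal problem.

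Our method uses the twist field $G$ of the transposition of $V\ot V$. As in the work of Frenkel, Huang and Lepowsky \cite[Section 5.6]{FHL} and of Dolan, Goddard and Montague \cite{DGM}, the field $G$ can be defined without any regularity, and all locality relations but one hold automatically. Sufficient conditions for relations of the remaining kind were proposed by Montague \cite{Mo}. It is a familiar idea in physics that the four-point function of $G$ is essentially the character of $V$ \cite{DFMS,W}. So modular invariance gives one matrix coefficient of the missing relation. Our main step is to deduce the whole relation from this coefficient, by two applications of the equality case of the Cauchy--Schwarz inequality. The model here is the theory of conformal nets, in which the twisted sector measures the $\mu$-index \cite{LX} and the $\mu$-index of a modular net can be read off from its character \cite{KL}. No nets are used in the proof. Once $G$ is local, regularity follows by formal calculus. For the bound on $\dim V_2$ we use the observation of Witten \cite{W} that $G$ behaves like a supercurrent at central charge $24$. The equality case uses the Casimir vectors of Matsuo \cite{Ma} and a differential equation of Tuite \cite{T}.

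The article is arranged in the following way. Section 2 collects the facts that we quote. In Section 3, we define the twist field and translate the modular invariance into an identity for it. Its locality is proved in Section 4, and the regularity of $V$ is deduced in Section 5. Section 6 treats central charge $24$.

\section{Preliminaries}

\subsection{Basic definitions}
Our terminology follows \cite{FHL,FLM,K}. Let $(V,Y,\1,\w)$ be a VOA of central charge $c$, with Virasoro operators $L(n)$. We write $Y(a,z)=\sum_n a_{(n)}z^{-n-1}$. For homogeneous $a$ we put $a_n=a_{(n+\wt a-1)}$, and $o(a)=a_0$ is extended linearly. For a Laurent polynomial $f$ we put
\[
a(f)=\Res_zf(z)Y(a,z),\qquad f^{[j]}=f^{(j)}/j!.
\]
The quotient $R(V)=V/C_2(V)$ is a graded commutative algebra with product $a_{(-1)}b$, and $R(V\ot W)=R(V)\ot R(W)$. A VOA is \emph{strongly regular} if it is simple, self-dual, rational, $C_2$-cofinite and of CFT-type. It is then \emph{holomorphic} if it has no irreducible module other than itself.

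We say that $V$ has a \emph{modular invariant character} if
\[
Z_V(\tau)=\sum_n(\dim V_n)q^{n-c/24},\qquad q=e^{2\pi\sqrt{-1}\tau},
\]
converges on the upper half plane and $Z_V(-1/\tau)=Z_V(\tau)$. The relation $(ST)^3=1$ in $PSL_2(\Z)$ then forces $c\in8\Z$.

\begin{theorem}[\cite{Z,DM}]\label{zhu}
A strongly regular holomorphic VOA has a modular invariant character.
\end{theorem}

For an irreducible $V$-module $N$ with top level $N_0$, set $\chi_N(a)=\tr_{N_0}o(a)/\dim N_0$.

\begin{theorem}[\cite{Z,Mi,Hu}]\label{c2facts}
Let $V$ be $C_2$-cofinite and of CFT-type.\\
(1) Irreducible admissible modules are ordinary. The functionals $\chi_N$ of inequivalent irreducible modules are linearly independent.\\
(2) A finitely generated admissible module has finite length and is the direct sum of the generalized eigenspaces of $L(0)$.
\end{theorem}

\subsection{Unitary vertex operator algebras}\label{sec:unitary}
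By a \emph{unitary} VOA we mean a VOA of CFT-type with an invariant bilinear form $(\,,)$, normalized by $(\1,\1)=1$, and an antilinear involutive automorphism $\theta$ such that $\la a|b\ra=(\theta a,b)$ is positive definite \cite{DL,CKLW}. Such a VOA is simple, and the bilinear form is symmetric. For quasi-primary $a$ of weight $k$ we have $(a_n)^*=(-1)^k(\theta a)_{-n}$. Lattice VOAs, $V^\natural$, and tensor products of unitary VOAs are unitary \cite{DL}.

Let $a\in V_k$ be quasi-primary and $v\in V$. For large $m$, the number $\|a_{-m}v\|^2=\la v|[(a_{-m})^*,a_{-m}]v\ra$ is a polynomial in $m$ of degree less than $2k$. Passing to derivatives, we get for all $a\in V_k$ and $v\in V$
\begin{equation}\label{order}
\|Y(a,x)v\|=O((1-x)^{-k})\qquad(x\uparrow1).
\end{equation}

Suppose that $c>1$. Then $V=\bigoplus_{i\ge0}W_i$ is an orthogonal sum of $\theta$-stable irreducible Virasoro modules, where $W_0$ is the subVOA generated by $\w$ and the other $W_i$ are Verma modules. Let $p_h$ be the number of summands of lowest weight $h$. Then $p_0=1$ and
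\begin{equation}\label{ph}
q^{c/24}Z_V(\tau)\prod_{n\ge1}(1-q^n)=1-q+\sum_{h\ge1}p_hq^h .
\end{equation}

\subsection{The permutation twisted module}
Let $\sigma$ be the transposition of $V\ot V$.

\begin{theorem}[\cite{BDM}]\label{bdm}
There are rational numbers $\gamma_j$ with the following property. Put $\Gamma(\zeta)=\exp(\sum_{j\ge1}\gamma_j\zeta^{-j}L(j))\,(2\zeta)^{-L(0)}$. For any VOA $V$, the formula
\begin{equation}\label{twisted}
Y^\sigma(a\ot b,\zeta^2)=Y(\Gamma(\zeta)a,\zeta)\,Y(\Gamma(-\zeta)b,-\zeta)
\end{equation}
makes $V$ a $\sigma$-twisted $V\ot V$-module. Its Virasoro operators are
\[
L_n=\tfrac12L(2n)+\tfrac{c}{16}\delta_{n,0}.
\]
\end{theorem}

In \eqref{twisted}, each matrix coefficient of $Y(\cdot,\zeta_1)Y(\cdot,\zeta_2)$ is summed to a rational function and evaluated at $(\zeta,-\zeta)$. The formula is stated in \cite{BDM} for $a=\1$ or $b=\1$, and the general case follows by associativity.

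We fix the notation
\[
A=(V\ot V)^\sigma,\qquad M=\bigoplus_{n\ge0}V_{2n},\qquad \Delta=c/16 .
\]
Then $M$ is an $A$-module with $M_{\Delta+n}=V_{2n}$. We write $t$ for the vacuum of $V$ regarded as an element of $M$, and $L_n$ for the Virasoro operators of $A$ on both $A$ and $M$. If $V$ is unitary, then so is $A$, and $M$ inherits $(\,,)$, $\theta$ and $\la\,|\,\ra$ from $V$.

\begin{lemma}\label{M}
Let $V$ be unitary. Then $M$ is spanned by the vectors $u_{(n)}t$ with $u\in A$. The form $(\,,)$ on $M$ is $A$-invariant, and $\theta(u_{(n)}w)=(\theta u)_{(n)}\theta w$.
\end{lemma}

\begin{proof}
We have $Y^\sigma(a\ot\1,\zeta^2)t=e^{\zeta L(-1)}\Gamma(\zeta)a$, and $\Gamma(\zeta)$ is invertible on $V[\zeta^{\pm1}]$. So the coefficients of the series $Y^\sigma(u,x)t$ span $V$. Those of even weight come from the $\sigma$-invariant part of $u$, which proves the first claim.

For primary $a\in V_k$ and $n\in\frac12\Z$, the modes $(a\ot\1)_n$ and $(\w\ot\1)_n$ act as $2^{-k}a_{2n}$ and $\frac14L(2n)+\frac{c}{32}\delta_{n,0}$. For the second tensor factor there is an additional sign $(-1)^{2n}$. Hence, if $V$ is identified with its graded dual by $(\,,)$, the twisted module and its contragredient agree on a generating set of $V\ot V$. They therefore coincide. The last claim holds because the $\gamma_j$ are real.
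\end{proof}

The following is a special case of the cyclic orbifold theory of holomorphic VOAs.

\begin{theorem}[\cite{CM,EMS}]\label{ems}
Let $V$ be strongly regular and holomorphic with $c\equiv8\pmod{16}$. Then the intertwining operators of type $\binom{A}{M\,M}$ form a one-dimensional space. A nonzero one makes $A\oplus M$ a vertex superalgebra with odd part $M$.
\end{theorem}

\section{The twist field}\label{sec:twist}

In this section, $V$ is a unitary VOA with $c\equiv8\pmod{16}$ and $c\ge24$. Thus $2\Delta$ is odd. We put $d=2\Delta-1\ge2$.

\subsection{Vertex operators on $A\oplus M$}
Let $\ca=A\oplus M$, an orthogonal sum. For $a,b\in M$ and $u\in A$, define $Y(a,x)$ on $\ca$ by
\begin{align}
Y(a,x)u&=e^{xL_{-1}}Y(u,-x)a,\label{def1}\\
(Y(a,x)b,u)&=\big(b,\,Y(e^{xL_1}(-1)^{L_0-\Delta}x^{-2L_0}a,x^{-1})u\big),\label{def2}
\end{align}
where $Y(a,x)b\in A((x))$. These are intertwining operators for $A$ \cite[Sections 5.4 and 5.5]{FHL}. In particular,
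\begin{equation}\label{comm}
[u(g),Y(a,x)]=\sum_{j\ge0}g^{[j]}(x)\,Y(u_{(j)}a,x)\qquad(u\in A,\ a\in\ca).
\end{equation}
For $a,b\in M$, the failure of locality is measured by the operators
\[
D(a,f;b,g)=a(f)b(g)+b(g)a(f)-\sum_{j\ge0}(a_{(j)}b)(f^{[j]}g).
\]

\begin{lemma}\label{onA}
The operators $D(a,f;b,g)$ vanish on $A$. Moreover,
\begin{equation}\label{skew}
Y(a,x)b=-e^{xL_{-1}}Y(b,-x)a\qquad(a,b\in M).
\end{equation}
\end{lemma}

\begin{proof}
Let $\cd$ be the span of these operators. By \eqref{comm} and the Leibniz rule,
\begin{equation}\label{Dcomm}
[u(p),D(a,f;b,g)]=\sum_{i\ge0}\big(D(u_{(i)}a,p^{[i]}f;b,g)+D(a,f;u_{(i)}b,p^{[i]}g)\big)
\end{equation}
for $u\in A$ and every Laurent polynomial $p$. So $\cd A$ is an ideal of $A$. For quasi-primary $a,b\in M$ with $\wt a=k$, the definitions give
\[
(\1,Y(a,x_1)Y(b,x_2)\1)=(-1)^{k-\Delta}(a,b)(x_1-x_2)^{-2k}.
\]
Since $2k$ is odd and $(a,b)=(b,a)$, this shows that $(\1,D(a,f;b,g)\1)=0$. Taking derivatives, we get $(\1,\cd\1)=0$. If $u\in A$ has positive weight and $D\in\cd$, then $(\1,Du)=(\1,[D,u_{(-1)}]\1)=0$. Thus the ideal $\cd A$ is orthogonal to $\1$, so it is zero. Formula \eqref{skew} follows from $\cd\1=0$ by the usual proof of skew symmetry \cite[Section 4.2]{K}.
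\end{proof}

The \emph{twist field} is $G(x)=Y(t,x)=\sum_{r\in\Z+1/2}G_rx^{-r-\Delta}$. By \eqref{def2} and Lemma \ref{M}, $G_r$ commutes with $\theta$ and $G_r^*=G_{-r}$. Write
\[
G(x)t=\sum_{n\ge0}\Sigma_nx^{n-2\Delta},\qquad\Sigma_n\in A_n,\quad\Sigma_0=\1,
\]
and put
\[
K_{r,s}=\sum_{k=0}^d\binom{r+\Delta-1}{d-k}(\Sigma_k)_{r+s}.
\]
By \eqref{skew}, $K_{r,s}=K_{s,r}$ on $\ca$. Lemma \ref{onA} says that
\begin{equation}\label{car}
G_rG_s+G_sG_r=K_{r,s}\qquad\text{on }A.
\end{equation}
In general this relation fails on $M$.

\subsection{The character and the vectors $\Sigma_n$}

\begin{lemma}\label{linear}
We have $\Sigma_n\in\bigoplus_iW_i\ot W_i$ and
\[
\|\Sigma_n\|^2=(-1)^n\la t|(\Sigma_n)_0t\ra=\sum_{0\le h\le n/2}p_h\,s_{n,h},
\]
where the numbers $s_{n,h}$ depend only on $c$, $n$ and $h$.
\end{lemma}

\begin{proof}
By \eqref{def1} and \eqref{def2}, $(\Sigma_n,u)=(-1)^n(t,u_0t)$ for $u\in A_n$. Taking $u=\Sigma_n=\theta\Sigma_n$ gives the first equality. If $\sigma u=-u$, then $(\Sigma_n,u)$ and $(t,Y^\sigma(u,x)t)$ both vanish. Hence, for $a\ot b$ of weight $n$,
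\begin{equation}\label{Sigma}
(\Sigma_n,a\ot b)=(-1)^n\big(\1,Y(\Gamma(1)a,1)Y(\Gamma(-1)b,-1)\1\big).
\end{equation}
By invariance of the form, the right side can be computed from the Virasoro action on $a$ and $b$ and from the form alone. It vanishes on $W_i\ot W_j$ for $i\ne j$. The square length of the component of $\Sigma_n$ in $W_i\ot W_i$ depends only on $n$ and on the isomorphism class of $W_i$.
\end{proof}

\begin{proposition}\label{cross}
If $V$ has a modular invariant character, then
\begin{equation}\label{crossing}
\la t|(G_rG_s+G_sG_r)t\ra=\la t|K_{r,s}t\ra\qquad\text{for all }r,s.
\end{equation}
In particular, $\|\Sigma_n\|^2=n^d/d!+O(n^{d-1})$.
\end{proposition}

\begin{proof}
Both sides vanish unless $s=-r$. In that case \eqref{crossing} reads
\begin{equation}\label{cross2}
\|\Sigma_{\Delta+r}\|^2+\|\Sigma_{\Delta-r}\|^2=\sum_{k=0}^d(-1)^k\binom{r+\Delta-1}{d-k}\|\Sigma_k\|^2 ,
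\end{equation}
where $\Sigma_n=0$ for $n<0$. By Lemma \ref{linear} and \eqref{ph}, this is an affine condition on finitely many coefficients of $Z_V$, and it depends only on $c$ and $r$.

The condition holds for the VOA of any even unimodular lattice of rank $c$. Indeed, by Theorem \ref{ems}, $\ca$ is then a vertex superalgebra after \eqref{def2} is multiplied by a nonzero scalar, and both sides of \eqref{crossing} are linear in that scalar.

Now $\eta^cZ_V$ is a modular form of weight $c/2$ for $SL_2(\Z)$ with constant term $1$. The theta series of the lattices $E_8^a\oplus\Lambda^b$ of rank $c$, where $\Lambda$ is the Leech lattice, form a basis of the forms of this weight. Hence $Z_V$ is an affine combination of the characters of their VOAs, and \eqref{cross2} holds for $V$.
\end{proof}

\section{Locality of the twist field}\label{sec:local}

We keep the assumptions of Section \ref{sec:twist} and suppose that $V$ has a modular invariant character. We shall prove that \eqref{car} holds on $M$.

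\subsection{Growth of four-point functions}
For homogeneous $a,b\in M$, let $[a,b]_n$ be the component of $Y(a,1)b$ in $A_n$. Put
\[
F_n(a,b)=\la\Sigma_n|[a,b]_n\ra,\qquad F(a,b;\lambda)=\sum_{n\ge0}F_n(a,b)\lambda^n .
\]

\begin{lemma}\label{euler}
If $a\in M_{\Delta+k}$ is quasi-primary, then
\[
F(a,t;\lambda)=(-1)^k(1-\lambda)^{-k}F(t,a;\lambda).
\]
\end{lemma}

\begin{proof}
Since $a$ and $t$ are quasi-primary, $L_1\Sigma_{m+1}=m\Sigma_m$ and $L_1[t,a]_{m+1}=(m-k)[t,a]_m$. By \eqref{skew},
\[
[a,t]_n=\sum_{m+j=n}(-1)^{k+m}\frac{L_{-1}^j}{j!}[t,a]_m,\qquad
\Sigma_n=\sum_{m+j=n}(-1)^{m}\frac{L_{-1}^j}{j!}\Sigma_m .
\]
Pair the first identity with $\Sigma_n$ and the second with $[t,a]_n$, and use $L_{-1}^*=L_1$. With $\lambda'=\lambda/(\lambda-1)$, the results are
\[
F(a,t;\lambda)=(-1)^kF(t,a;\lambda'),\qquad F(t,a;\lambda)=(1-\lambda)^kF(t,a;\lambda').\qedhere
\]
\end{proof}

\begin{lemma}\label{asym}
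For homogeneous $b\in M$, we have
\[
F_n(t,b)=\frac{n^d}{d!}\la t|b\ra+O(n^{d-1/2}).
\]
\end{lemma}

\begin{proof}
Fix an integer $l\ge d$. All implied constants may depend on $l$. Let $X_n$ be the maximum of $|F_m(t,b)|$ over all $m\le n$ and all homogeneous unit vectors $b\in M$ of weight at most $\Delta+l$. Put $\mu_n=n^d/d!$.

The space $M$ is spanned by the vectors $L_{-1}^ja$ with $a$ quasi-primary, and $[L_{-1}a,t]_n=(n-\wt a-\Delta)[a,t]_n$ for all homogeneous $a$. So Lemma \ref{euler} gives
\[
F_n(a,t)=O(n^kX_n)\qquad(a\in M_{\Delta+k},\ k\le l).
\]
For $1\le k\le d$ and $|p|\le l$, formula \eqref{comm} then gives
\begin{align*}
\la\Sigma_n|(\Sigma_k)_p\Sigma_{n+p}\ra
&=F_n(t,(\Sigma_k)_pt)+\sum_{j\ge0}\binom{p+k-1}{j}F_n((\Sigma_k)_{(j)}t,t)\\
&=O(n^{k-1}X_n),
\end{align*}
because $(\Sigma_k)_{(j)}t$ has weight at most $\Delta+k-1$. Suppose that $r-n$ stays bounded and that $p=r-s$ satisfies $|p|\le l$. The coefficient of $(\Sigma_k)_p$ in $K_{r,-s}$ is $O(n^{d-k})$. Using Proposition \ref{cross} for the term $k=0$, we obtain
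\begin{equation}\label{Kest}
\la\Sigma_n|K_{r,-s}\Sigma_{n+p}\ra=\delta_{r,s}\,\mu_n^2+O(n^{2d-1}+n^{d-1}X_n).
\end{equation}

Let $b$ be one of the unit vectors in the definition of $X_n$, and let $r=n-\wt b$. By \eqref{car},
\[
|F_n(t,b)|^2=|\la G_r\Sigma_n|b\ra|^2\le\|G_r\Sigma_n\|^2\le\la\Sigma_n|K_{r,-r}\Sigma_n\ra .
\]
Hence $X_n^2=O(n^{2d}+n^{d-1}X_n)$, and so $X_n=O(n^d)$. The error in \eqref{Kest} is therefore $O(n^{2d-1})$.

Now let $1\le p\le l$ and $r=n-\Delta$. Put $B=G_r+G_{r+p}$ and $u=B^*t=\Sigma_n+\Sigma_{n+p}$. By \eqref{car} and \eqref{Kest},
\[
\|Bu\|^2\le\la u|(B^*B+BB^*)u\ra=4\mu_n^2+O(n^{2d-1}).
\]
On the other hand, $\la t|Bu\ra^2=\|u\|^4=4\mu_n^2+O(n^{2d-1})$. So the part of $Bu$ orthogonal to $t$ has norm $O(n^{d-1/2})$. Its component in $M_{\Delta+p}$ is $G_r\Sigma_{n+p}$, which proves the lemma for $b\in M_{\Delta+p}$. The case $b=t$ is in Proposition \ref{cross}, and $l$ was arbitrary.
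\end{proof}

\begin{lemma}\label{poly}
Let $a=u^1_{(j_1)}\cdots u^k_{(j_k)}t$, where the $u^i\in A$ are homogeneous and $j_i\ge0$. There is an exponent $\kappa$ such that $F_n(a,b)=O(n^\kappa)$ for every homogeneous $b\in M$.
\end{lemma}

\begin{proof}
Define $\ell(v)=\la t|G(1)v\ra=\sum_n\la\Sigma_n|v\ra$ for $v\in A$. Up to a power of $\lambda$, the series $F(a,b;\lambda)$ equals $\ell(Y(a,\lambda)b)$. Let $\mathcal F$ be the $\C[\lambda^{\pm1}]$-span of the series $\ell(G(\lambda)b)$. By Lemma \ref{asym}, the elements of $\mathcal F$ have coefficients of size $O(n^d)$. Call $a$ \emph{good} if one power of $1-\lambda$ carries $\ell(Y(a,\lambda)b)$ into $\mathcal F$ for all $b$. The vector $t$ is good. It suffices to show that $u_{(j)}a$ is good whenever $a$ is good, $u\in A$ and $j\ge0$.

Choose $m$ with $u_{(i)}t=0$ for $i\ge m$, and put $g(z)=z^{-m-j-2}(z-1)^m(z-\lambda)^j$. By \eqref{comm}, $u(g)$ commutes with $G(1)$. It is a combination of modes which raise the weight, so its image is orthogonal to $t$. Hence $\ell\circ u(g)=0$. Applying this to $Y(a,\lambda)b$, we get
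\[
\sum_{i\ge j}g^{[i]}(\lambda)\,\ell(Y(u_{(i)}a,\lambda)b)=-\ell(Y(a,\lambda)u(g)b).
\]
Since $g^{[j]}(\lambda)=\lambda^{-m-j-2}(\lambda-1)^m$, the claim follows by descending induction on $j$.
\end{proof}

\subsection{The vertex superalgebra structure}
For $0<x<1$ we regard $Y(a,x)b$ as an element of $\prod_n\ca_n$. All modes act on this space. For two of its elements we put
\[
\la\xi|\xi'\ra_x=(1-x^2)^{2\Delta}\sum_n\la\xi_n|\xi'_n\ra
\]
when the series converges absolutely. Limits are taken as $x\uparrow1$. Let $I_m=(z-1)^m\C[z^{\pm1}]$.

\begin{lemma}\label{limit}
Let $Z=u^1(g_1)\cdots u^k(g_k)$ with $u^i\in A$, and let $b\in M$. Then $\la G(x)t|ZG(x)b\ra_x$ converges absolutely. There is an integer $m$, depending only on the $u^i$, such that
\[
\la G(x)t|ZG(x)b\ra_x\longrightarrow\la t|Zb\ra\qquad\text{if }g_1,\dots,g_k\in I_m .
\]
\end{lemma}

\begin{proof}
By \eqref{comm}, $ZG(x)b-G(x)Zb$ is a finite sum of terms $\gamma(x)Y(a,x)b'$. Here $a$ runs through a finite set of vectors as in Lemma \ref{poly}, and $\gamma$ is a nonempty product of derivatives of the $g_i$. This set and the orders of the derivatives depend only on the $u^i$. Up to a power of $x$, the pairing of $G(x)t$ with $Y(a,x)b'$ is $F(a,b';x^2)$. The exponent in Lemma \ref{poly} does not depend on $b'$. So these terms converge absolutely, and they tend to $0$ if $m$ is large. Finally, $\la G(x)t|G(x)Zb\ra_x\to\la t|Zb\ra$ by Lemma \ref{asym}, since $d+1=2\Delta$.
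\end{proof}

If $Z$ is a product of modes of $A$, then Lemma \ref{limit} applied to $Z^*Z$ and $Z^*K_{r,-r}Z$, together with \eqref{car}, shows that $ZG(x)t$ and $G_rZG(x)t$ have finite norm. This justifies, mode by mode, the use of adjoints in the next proof.

\begin{theorem}\label{super}
The space $\ca$ is a vertex superalgebra with even part $A$ and odd part $M$.
\end{theorem}

\begin{proof}
Fix a quasi-primary $u\in A$ and an integer $m$ which is large in terms of $u$. Let $g\in I_m$, and let $Z,Z'\in\{1,u(g)^*\}$. Note that $u(g)^*=(\theta u)(\tilde g)$ with $\tilde g\in I_m$. Let $f\in I_m$ be such that $Q=t(f)$ is equal to its adjoint. Put
\[
K=\tfrac12\sum_{j\ge0}(t_{(j)}t)(f^{[j]}f),\qquad v=Qt\in A .
\]
Then $Q^2=K$ on $A$, and $\|v\|^2=\la t|Kt\ra$ by Proposition \ref{cross}. We compare the vectors
\[
\xi_Z=QZG(x)t,\qquad \xi'=G(x)v .
\]

Since $Q^2=K$ on $A$, Lemma \ref{limit} gives
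\begin{equation}\label{l1}
\la\xi_Z|\xi_{Z'}\ra_x=\la G(x)t|Z^*KZ'G(x)t\ra_x\longrightarrow\la Zt|KZ't\ra .
\end{equation}
Let $v',v''$ be homogeneous components of $v$, and let $r-s=\wt v''-\wt v'$. For large $r$ we have
\[
\la G_{-r}v'|G_{-s}v''\ra=\la v'|K_{r,-s}v''\ra=\frac{r^d}{d!}\la v'|v''\ra+O(r^{d-1}).
\]
Hence
\begin{equation}\label{l2}
\la\xi'|\xi'\ra_x\longrightarrow\|v\|^2 .
\end{equation}
Since $v\in A$, Lemma \ref{onA} gives
\[
QG(x)v=-G(x)Qv+\sum_{j=0}^df^{[j]}(x)\,Y(\Sigma_{d-j},x)v .
\]
For $m\ge d$, the last sum has bounded norm as $x\uparrow1$, by \eqref{order} applied to $A$. Its norm for $\la\,|\,\ra_x$ thus tends to $0$, while that of $ZG(x)t$ is bounded by Lemma \ref{limit}. Another application of that lemma yields
\begin{equation}\label{l3}
\la\xi_Z|\xi'\ra_x=\la ZG(x)t|QG(x)v\ra_x\longrightarrow-\la Zt|Q^2t\ra .
\end{equation}

For $Z=Z'=1$, formulas \eqref{l1}--\eqref{l3} show that
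\[
\la\xi_1+\xi'|\xi_1+\xi'\ra_x\longrightarrow\la t|Kt\ra+\|v\|^2-2\|v\|^2=0 .
\]
Now take $Z=u(g)^*$. By \eqref{l1} and the Cauchy--Schwarz inequality, $\la\xi_Z|\xi_1+\xi'\ra_x\to0$. In view of \eqref{l1} and \eqref{l3}, this means that
\begin{equation}\label{key}
\la t|u(g)(K-Q^2)t\ra=0 .
\end{equation}

Define the series $D(x_1,x_2)$ by
\[
D(t,f_1;t,f_2)=\Res_{x_1}\Res_{x_2}f_1(x_1)f_2(x_2)D(x_1,x_2).
\]
It is symmetric, and $D(t,f;t,f)=2(Q^2-K)$. The $f\in I_m$ with $t(f)^*=t(f)$ form a real form of $I_m$. So polarization of \eqref{key} gives
\[
\big((z-1)(x_1-1)(x_2-1)\big)^m\la t|Y(u,z)D(x_1,x_2)t\ra=0 .
\]
The series $\la t|Y(u,z)D(x_1,x_2)t\ra$ is homogeneous in $(z,x_1,x_2)$. Taking the part of lowest total degree, we see that it vanishes. As $u$ was an arbitrary quasi-primary vector, Lemma \ref{M} gives $D(x_1,x_2)t=0$.

For $u\in A$ and large $k$, formula \eqref{Dcomm} now shows that
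\[
(z-x_1)^k(z-x_2)^kD(x_1,x_2)Y(u,z)t=0 .
\]
If $D(x_1,x_2)Y(u,z)t$ were nonzero, its lowest coefficient in $z$ would contradict this. Hence $D(x_1,x_2)=0$ on $M$, and $G(x)$ is local with itself on $\ca$. Each $Y(u_{(n)}t,x)$ is the $n$-th product of $Y(u,x)$ and $G(x)$. By Dong's lemma \cite[Lemma 3.2]{K}, all the fields $Y(a,x)$ are mutually local. The vacuum and translation axioms hold by construction.
\end{proof}

\section{Regularity of unitary VOAs with modular invariant character}

In the first two subsections we keep the assumptions of Section \ref{sec:local}. Put
\[
S(x_1,x_2)=(x_1-x_2)^{2\Delta}G(x_1)G(x_2).
\]
By Theorem \ref{super}, $S$ is symmetric, $S(x_1,x_2)w\in\ca[[x_1,x_2]][x_1^{-1},x_2^{-1}]$ for $w\in\ca$, and
\begin{equation}\label{assoc}
S(x+x_0,x)=\sum_{n\ge0}x_0^n\,Y(\Sigma_n,x),\qquad\text{in particular }S(x,x)=1 .
\end{equation}
Moreover, $K_{r,-r}$ is a polynomial in $r$ with leading term $r^d/d!$. Taking its $d$-th difference at $r=1-\Delta,\dots,\Delta$, we get
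\begin{equation}\label{span}
w\in\sum_{|r|\le\Delta}\C\,G_{-r}G_rw\qquad(w\in\ca).
\end{equation}

\subsection{$C_2$-cofiniteness}

\begin{proposition}\label{c2}
The part of even weight of $R(V)$ is finite dimensional.
\end{proposition}

\begin{proof}
Write $R=R(V)$, and use the same letters for elements of $M\subset V$ and their images in $R$. We have $Y(a,\zeta)Y(b,-\zeta)\1=e^{-\zeta L(-1)}Y(a,2\zeta)b$. The components of this vector of weight greater than $\wt a+\wt b$ lie in $C_2(V)$. On $M$, the operator $L_{-1}=\frac12L(-2)$ induces multiplication by $\w/2$. So \eqref{twisted} and \eqref{def1} give, for $u\in A_k$,
\begin{equation}\label{modC2}
G(x)u=e^{x\w/2}\,p_u(x)\ \text{ in }R((x)),\qquad p_u(x)\in R_{\le k}[x^{-1}].
\end{equation}
Here $p_u$ has no positive powers of $x$, because its component in $R_j$ is a multiple of $x^{j/2-k}$.

Consider $P(x_1,x_2)=e^{-(x_1+x_2)\w/2}S(x_1,x_2)t$, with coefficients in $R$. By \eqref{modC2}, it has degree at most $2\Delta$ in $x_1$. It is symmetric, so it is a Laurent polynomial. Since $P(x,x)=e^{-x\w}$, the element $\w$ is nilpotent in $R$.

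Next let $w\in V_n$, where $n>4\Delta$ is even. For $|r|\le\Delta$, the vector $G_rw\in A$ has weight at most $n/2+2\Delta<n$. By \eqref{span} and \eqref{modC2}, we have $w\in\w R_{n-2}$. Iterating, we find that $R_n=0$ for all large even $n$.
\end{proof}

\subsection{Irreducible modules}
Let $N$ be an irreducible ordinary $V$-module whose top level $N_0$ has weight $h$, and let $N'$ be its contragredient. The normalized trace over $N_0$ of $Y(a^1,z_1)\cdots Y(a^m,z_m)$ is a rational function. We transport it by the M\"obius transformation $z=(\zeta-1)/(\zeta+1)$ and obtain correlation functions
\[
\la a^1(\zeta_1)\cdots a^m(\zeta_m)\ra_N
\]
on the sphere, with $N$ and $N'$ placed at $\zeta=1$ and $\zeta=-1$. We use two standard properties of these functions \cite{FHL,FB}. First, when some of the points approach another one, the expansion is given by the vertex operators of $V$. Second, the poles at $\zeta_i=\pm1$ have order at most $\wt a^i$, and the coefficient of that order is obtained by letting $o(a^i)$ act on the top level of $N$ or $N'$.

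For $w\in M$, define $\hat w\in\prod_nM_n$ and $\phi(w)\in\C$ by
\[
(w',\hat w)=\la w'(\infty)\,w(0)\ra_N\quad(w'\in M),\qquad\phi(w)=(t,\hat w),
\]
with the coordinate $1/\zeta$ at $\infty$. Then $\phi(t)=1$.

\begin{lemma}\label{ward}
Let $u\in A_k$ and $w,w'\in M$.\\
(1) The series $(w',\widehat{Y(u,x)w})$ and $(w',Y(u,x)\hat w)$ are the expansions at $0$ and $\infty$ of one rational function. Its only other pole is at $x=1$, and has order at most $k$.\\
(2) $(L_{n+1}-L_n)\hat w=\big((L_{n+1}-L_n)w\big)^{\wedge}+2h\,\hat w$.\\
(3) $(1-x)^{2h}\phi(G(x)u)$ is a polynomial in $x^{-1}$. Let $\psi(u)$ be its constant term. For $a\in V_k$ we have
\[
\psi(a\ot\1+\1\ot a)=(-1)^k(\chi_N(a)+\chi_{N'}(a)).
\]
\end{lemma}

\begin{proof}
For $a\ot b$ of weight $k$, consider
\[
\la w'(\infty)\,(\Gamma(\zeta)a)(\zeta)\,(\Gamma(-\zeta)b)(-\zeta)\,w(0)\ra_N ,
\]
and extend linearly. For $u\in A$ the result is even in $\zeta$, so it is a rational function of $x=\zeta^2$. By \eqref{twisted}, it has the expansions in (1). The operator $\Gamma(\zeta)$ is $(2\zeta)^{-L(0)}$ plus terms which lower the weight. Hence the pole at $x=1$ has order at most $k$. For $u=a\ot\1+\1\ot a$ and $w=w'=t$, the coefficient of $(x-1)^{-k}$ is $\chi_N(a)+\chi_{N'}(a)$. For the conformal vector of $A$ and any $w,w'$, the coefficient of $(x-1)^{-2}$ is $2h(w',\hat w)$. Multiplying by $x^{n+1}(x-1)$ and taking residues gives (2).

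Take $n=-1$ in (2) and pair with $t$. We get $\phi(L_{-1}w)=(\wt w+2h-\Delta)\phi(w)$, and therefore
\[
\phi(e^{xL_{-1}}w)=(1-x)^{\Delta-2h-\wt w}\phi(w).
\]
Let $\rho$ be the rational function in (1) for $w=w'=t$. By \eqref{def1},
\[
(1-x)^{2h}\phi(G(x)u)=(1-y)^k\rho(y),\qquad y=\frac{x}{x-1}.
\]
Since $t$ has the lowest weight in $M$, we have $\rho(y)=O(y^{-k})$ at $\infty$. So the right side has a pole only at $y=0$, and is a polynomial in $y^{-1}=1-x^{-1}$. Its value at $x=\infty$ is its value at $y=1$, which proves (3).
\end{proof}

\begin{proposition}\label{onemodule}
We have $\chi_N+\chi_{N'}=2\chi_V$.
\end{proposition}

\begin{proof}
For $w\in M$ put
\[
S_w=\phi(S(x_1,x_2)w),\qquad S'_w=(t,S(x_1,x_2)\hat w),\qquad P_w=(1-x_1)^{2h}(1-x_2)^{2h}S_w .
\]
By Lemma \ref{ward}(3), $P_w$ has degree at most $2\Delta$ in $x_1$. It is symmetric, so it is a Laurent polynomial. Since $P_t(x,x)=(1-x)^{4h}$, the number $4h$ is a nonnegative integer. In particular, $S_w^2$ is a rational function.

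Since $G_r$ is adjoint to $G_{-r}$, the series $S_w'$ lies in $\C[[x_1^{-1},x_2^{-1}]][x_1,x_2]$. It has degree at most $2\Delta$ in $x_1$, and its coefficient of $x_1^{2\Delta}$ is
\begin{equation}\label{top}
(\1,G(x_2)\hat w)=\phi(w)x_2^{-2\Delta}+\text{lower powers of }x_2 .
\end{equation}
Substitute $x_1=x+x_0$ and $x_2=x$. By \eqref{assoc} and Lemma \ref{ward}(1), the coefficients of $x_0^n$ in $S_w$ and in $S_w'$ are the expansions at $0$ and $\infty$ of the same rational function of $x$. This substitution is injective on $\C[[x_1^{-1},x_2^{-1}]][x_1,x_2]$, since the homogeneous parts of such a series are Laurent polynomials. Hence $(S'_w)^2$ is the expansion at infinity of $S_w^2$. For $w=t$, the former has degree $4\Delta$ in $x_1$ by \eqref{top}, and the latter has degree at most $4\Delta-4h$. Thus $h=0$.

Now $S_w=P_w$ is a Laurent polynomial, and the same argument gives $S_w=S'_w$. Comparing the coefficients of $x_1^{2\Delta}$, we obtain
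\[
\psi(G_rw)=(\1,G_r\hat w)\qquad\text{for all }r\text{ and all }w\in M.
\]
Let $X=L_1-L_0$. Then $[X,G_r]$ is a combination of modes of $G$, and $X\hat w=\widehat{Xw}$ by Lemma \ref{ward}(2). Therefore
\[
\psi(XG_rw)=(\1,XG_r\hat w)=0 .
\]
By \eqref{span}, $\psi\circ X=0$ on $A$. So $\psi$ vanishes on the quasi-primary vectors of positive weight. By Lemma \ref{ward}(3), $\chi_N+\chi_{N'}$ vanishes on such vectors of $V$. Since $o(L(-1)a)=-(\wt a)\,o(a)$, it vanishes on $V_k$ for all $k>0$, as does $\chi_V$.
\end{proof}

\subsection{Rationality}

\begin{lemma}\label{rational}
Let $V$ be a unitary $C_2$-cofinite VOA whose only irreducible module is $V$. Then $V$ is rational.
\end{lemma}

\begin{proof}
By Theorem \ref{c2facts}(2), it suffices to split an extension $0\to V\to E\to V\to0$. Let $e\in E$ be a lift of $\1$ of generalized weight $0$. Then $b=L(-1)e$ lies in the weight one space of the submodule $V$. For $a\in V$ we have $a_{(n)}b=L(-1)a_{(n)}e+na_{(n-1)}e$. Hence the sum in
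\[
b_{(0)}a=\sum_{n\ge0}(-1)^{n+1}\frac{L(-1)^n}{n!}a_{(n)}b
\]
telescopes to zero. So $b_{(0)}=(\theta b)_{(0)}=0$ on $V$. If $b\neq0$, there is a $\theta$-fixed vector $b'\in V_1$ with $(b',b')>0$ and $b'_{(0)}=0$. Then $V$ is the tensor product of the Heisenberg VOA generated by $b'$ and its commutant \cite[Theorem 1.7.3]{FLM}, which contradicts $C_2$-cofiniteness. Thus $L(-1)e=0$, and $a\mapsto a_{(-1)}e$ is a module map \cite{Li} which splits the extension.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
A unitary VOA has a modular invariant character if and only if it is strongly regular and holomorphic.
\end{theorem}

\begin{proof}
One implication is Theorem \ref{zhu}. Conversely, let $V$ be unitary with modular invariant character, so that $c\in8\Z$. Choose $k\ge1$ with $c+8k\equiv8\pmod{16}$ and $c+8k\ge24$. Let $U$ be the VOA of the lattice $E_8^k$. Then $V\ot U$ satisfies the assumptions of Section \ref{sec:local}.

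By Proposition \ref{c2}, the part of even weight of $R(V)\ot R(U)$ is finite dimensional. Since $R(U)$ is nonzero in weights $0$ and $1$, the VOA $V$ is $C_2$-cofinite, and so is $V\ot U$. By Proposition \ref{onemodule} and Theorem \ref{c2facts}(1), $V\ot U$ has only one irreducible module. Hence the same is true of $V$, and Lemma \ref{rational} shows that $V$ is rational.
\end{proof}

\section{Unitary VOAs of central charge 24}

\subsection{The case $V_1\ne0$}
There are exactly $70$ strongly regular holomorphic VOAs of central charge $24$ with $V_1\ne0$, one for each nonzero Lie algebra in Schellekens' list \cite{EMS,LL,LS,BLS,MS}. All of them are unitary \cite{La,CGGH}. Theorem \ref{main} therefore gives the following.

\begin{corollary}\label{seventy}
Up to isomorphism, there are exactly $70$ unitary VOAs $V$ of central charge $24$ with modular invariant character and $V_1\neq0$. Each is determined by the Lie algebra $V_1$.
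\end{corollary}

\subsection{The case $V_1=0$}
Let $V$ be any unitary VOA with $c=24$ and $V_1=0$. We make no assumption on its character. The results of Section \ref{sec:twist} before Proposition \ref{cross} apply, with $\Delta=3/2$. Let $a^1,\dots,a^{p_2}$ be an orthonormal basis of $\theta$-fixed vectors for the primary subspace of $V_2$, so that $\dim V_2=p_2+1$. The \emph{Casimir vectors} are
\[
\kappa_n=\sum_ia^i_{(3-n)}a^i\in V_n .
\]

\begin{lemma}\label{bound}
We have $p_2\le196883$. If equality holds, then $\kappa_n\in W_0$ for $n\le10$.
\end{lemma}

\begin{proof}
Here $A_1=0$, and $A_2$ is spanned by the conformal vector $\w_A$, which has square length $24$. Since $(\Sigma_2,\w_A)=\Delta$, we have $\Sigma_2=\w_A/16$. So \eqref{car} gives
\[
G_{5/2}G_{-5/2}+G_{-5/2}G_{5/2}=3+\tfrac1{16}L_0\qquad\text{on }A .
\]
Put $\nu=\|\Sigma_4\|^2$. As $\Sigma_4=G_{-5/2}t$, we have $G_{5/2}\Sigma_4=\nu t$. Hence
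\[
\nu^2+\|G_{-5/2}\Sigma_4\|^2=\tfrac{13}{4}\nu .
\]
From $[L_m,G_r]=(\frac m2-r)G_{m+r}$ we get $\la L_{-5}t|G_{-5/2}\Sigma_4\ra=5\nu$. Since $A$ has central charge $48$, we have $\|L_{-5}t\|^2=495$. The Cauchy--Schwarz inequality gives $\|G_{-5/2}\Sigma_4\|^2\ge\frac{5}{99}\nu^2$. Therefore
\[
\nu\le\tfrac{99}{32},
\]
and equality implies $G_{-5/2}\Sigma_4\in\C L_{-5}t\subset W_0$.

By Lemma \ref{linear} and \eqref{Sigma}, we have $\Sigma_4=u'+2^{-8}u$, where $u=\sum_ia^i\ot a^i$ and $u'\in W_0\ot W_0$ is independent of $V$. Thus $\nu=s_{4,0}+2^{-16}p_2$. For $V^\natural$ we have $p_2=196883$, and Proposition \ref{cross} gives $\nu=3+\frac3{32}=\frac{99}{32}$. This proves the inequality.

Suppose that equality holds. Let $\pi$ be the projection of $V$ onto $W_0^\perp$, which commutes with all $L(n)$. Since $\pi G(x)u'=0$, we have $\pi G_{-5/2}u=0$. The vector $u$ is primary, so applying the $L_m$ with $m>0$ shows that $\pi G_ru=0$ for all $r\ge-5/2$. In other words, $\pi G(x)u$ has no component in $V_n$ for $n\le10$. By \eqref{twisted} and \eqref{def1}, with $\zeta^2=-x$,
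\[
G(x)u=e^{xL(-2)/2}\,e^{-\zeta L(-1)}\sum_{n\ge0}(2\zeta)^{n-8}\kappa_n .
\]
Induction on $n$ now gives $\pi\kappa_n=0$ for $n\le10$.
\end{proof}

Let $J=Z_{V^\natural}=q^{-1}+196884q+\cdots$. The argument for the next lemma is due to Tuite \cite{T}.

\begin{lemma}\label{mlde}
If $p_2=196883$, then $Z_V=J$.
\end{lemma}

\begin{proof}
The projection of $\kappa_n$ to $W_0$ depends only on $c$ and $p_2$. So, by Lemma \ref{bound}, the vectors $\kappa_0,\dots,\kappa_6$ are the same elements of $W_0$ for $V$ as for $V^\natural$.

We use Zhu's square bracket modes and recursion formulas \cite[Section 4]{Z}, which are formal identities valid in any VOA. The vector $\sum_ia^i[-3]a^i$ is a combination of $\kappa_0,\dots,\kappa_6$ of square bracket weight $6$. Its trace function can be computed in two ways: as that of a Virasoro descendant of the vacuum, and by the recursion, which reduces it to the trace functions of $\sum_ia^i[1]a^i$ and $\sum_ia^i[3]a^i$. Let $\partial$ be the Serre derivative and $E_4,E_6$ the Eisenstein series with constant term $1$. The result is an equation
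\begin{equation}\label{ode}
(\gamma\,\partial^3+\alpha E_4\partial+\beta E_6)Z=0
\end{equation}
with constants $\alpha,\beta,\gamma$, which is satisfied by both $Z_V$ and $J$.

This equation is not trivial. Indeed, it is the trace of an operator identity
\[
o(v)=\sum_i\sum_{m>0}m^2a^i_{-m}a^i_m,\qquad v\in W_0,
\]
where $v$ is $\sum_ia^i[-3]a^i$ plus multiples of $\sum_ia^i[1]a^i$ and $\1$. The indicial polynomial of \eqref{ode}, evaluated at $h-1$, is the eigenvalue of $o(v)$ on a primary vector of weight $h$. On $a^1$ this eigenvalue is $4$.

With $j=J+744$, Ramanujan's formulas give $E_4\partial J=-E_6j$ and $\partial^3J=-E_6(\frac{14}9j-384)$. Since $J$ solves \eqref{ode}, we find $\beta=\frac{16}{31}\gamma$ and $\alpha=(\frac{16}{31}-\frac{14}{9})\gamma$. So $\gamma\ne0$, and the indicial polynomial is
\[
\gamma\,(s+1)\big(s^2-\tfrac32s+\tfrac{16}{31}\big).
\]
Its only integer root is $-1$. As $Z_V-J\in\C[[q]]$ is a solution, it vanishes.
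\end{proof}

\begin{theorem}\label{kissing}
Let $V$ be a unitary VOA of central charge $24$ with $V_1=0$. Then $\dim V_2\le196884$. Equality holds if and only if $V$ is strongly regular and holomorphic.
\end{theorem}

\begin{proof}
The inequality is Lemma \ref{bound}. If equality holds, then $Z_V=J$ by Lemma \ref{mlde}, and Theorem \ref{main} applies. Conversely, if $V$ is strongly regular and holomorphic, then $Z_V=q^{-1}+O(q)$ is a modular function by Theorem \ref{zhu}. Hence $Z_V=J$.
\end{proof}

\end{document}
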